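\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Gla}{Gla}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\meas}{meas}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{The Glassey exponent is the threshold for energy decay for the wave equation with nonlinear damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponents for which the damping in $u_{tt}-\Delta u+|u_t|^{p-1}u_t=0$ on $\R^n$, $n\geq2$, dissipates the whole energy. For $1<p\leq\frac{n+1}{n-1}$ the energy of every finite energy solution tends to zero. For larger $p$ every such solution is asymptotic to a free wave, which in general is not zero. No smallness or symmetry is assumed. This closes the gap left by Mochizuki and Motai in 1995. The result is a special case of an integral criterion for general superlinear damping terms with a variable coefficient. In the previously open range we also obtain decay rates and the exact order of the time needed to lose half of the energy. The proof adapts the comparison argument on a characteristic strip which Zhou and Palmieri--Tu used to prove blow-up. The main new step is to show that the energy cannot escape from such a strip.
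\end{abstract}

\begin{flushleft}
\textbf{AMS Classification (2020)} Primary: 35B40, 35L71; Secondary: 35B33, 35P25
\end{flushleft}

\section{Introduction}

The subject of this paper is the long time behavior of the wave equation with nonlinear damping
\begin{align}\label{model}
\begin{cases}
u_{tt}-\Delta u+|u_t|^{p-1}u_t=0, & x\in\R^n,\ t>0,\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x), & x\in\R^n,
\end{cases}
\end{align}
where $n\geq2$ and $p>1$. We write $\partial=(\partial_t,\nabla)$ and define the energy by
\[
E[u](t)\doteq\frac12\int_{\R^n}|\partial u(t,x)|^2\dd x .
\]
By the work of Lions and Strauss \cite{LS}, problem \eqref{model} is globally well posed in $H^1\times L^2$, and $E[u]$ is nonincreasing. The \emph{energy decay problem} asks whether $E[u](t)\to0$ as $t\to\infty$. Dispersion makes $u_t$ small, and for large $p$ this switches the damping off before it has absorbed the wave.

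Mochizuki and Motai \cite{MM95} proved that the energy tends to zero if $1<p\leq1+\frac2n$, and that it does not tend to zero for suitable small data if $p>1+\frac2{n-1}$. Todorova and Yordanov \cite{TY} improved the logarithmic rate of \cite{MM95} to a polynomial one for $n\geq3$ and $1<p\leq\frac{n+2}{n+1}$. For the one-dimensional problem see \cite{WY}. In the intermediate range
\begin{align}\label{gap}
1+\frac2n<p\leq1+\frac2{n-1},
\end{align}
decay is known for small, smooth, compactly supported data when $(n,p)=(2,3)$, from the asymptotic analysis in \cite{KMuS,KMaS}. To the best of our knowledge, the problem for general data has remained open throughout \eqref{gap}. Above this range, large solutions are known to be asymptotically free under further restrictions on $p$, on $n$ or on the symmetry (cf.\ \cite{MM96,TUY}).

The upper endpoint in \eqref{gap} is the \emph{Glassey exponent} $p_{\Gla}(n)\doteq\frac{n+1}{n-1}$, which is familiar from the equation $u_{tt}-\Delta u=|u_t|^p$. Zhou \cite{Zhou} proved that small solutions of that equation can blow up for $1<p\leq p_{\Gla}(n)$, and Palmieri and Tu \cite{PT} extended his method to models with scale-invariant damping and mass (see \cite{Ham,NP} for recent results on related models). In \cite{Zhou,PT} one keeps only a strip of fixed width along a characteristic. H\"older's inequality on the strip then leads to
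\begin{align}\label{blowupODE}
G'(t)\geq c\,t^{-\frac{n-1}2(p-1)}G(t)^p,
\end{align}
and the weight fails to be integrable exactly when $p\leq p_{\Gla}(n)$.

This suggests an explanation of the gap \eqref{gap}. The exponent $1+\frac2n$ arises from H\"older's inequality on the support of the solution, whose volume is of order $t^n$. A strip along the light cone has volume of order $t^{n-1}$, and on it one should find an inequality like \eqref{blowupODE}, with the opposite sign, for the energy. Our aim is to carry this out and to prove that $p_{\Gla}(n)$ is the critical exponent for \eqref{model}.

The method does not rely on the power structure, so we treat the more general problem
\begin{align}\label{general}
\begin{cases}
u_{tt}-\Delta u+b(t,x)\,\alpha(|u_t|)\,u_t=0, & x\in\R^n,\ t>0,\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x), & x\in\R^n.
\end{cases}
\end{align}
Throughout the paper $\alpha:[0,\infty)\to[0,\infty)$ is continuous and nondecreasing, and $b$ is a $\mathcal C^1$ function such that
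\begin{align}\label{hypb}
B^{-1}\leq(1+t+|x|)^{\sigma}\,b(t,x)\leq B,\qquad (1+t+|x|)\,|\partial b(t,x)|\leq B\,b(t,x)
\end{align}
for some $\sigma\in[0,1)$ and $B\geq1$. Decaying coefficients were considered already in \cite{MM95} for $\alpha(s)=s^{p-1}$. In that case the gap is $1+\frac{2(1-\sigma)}n<p\leq1+\frac{2(1-\sigma)}{n-1}$.

\section{Main results}

For data in $\mathcal C_0^\infty$, problem \eqref{general} has a unique global strong solution, and the energy of the difference of two such solutions is nonincreasing (Proposition \ref{existence}). For data in $H^1\times L^2$, the \emph{finite energy solution} is the limit of strong solutions whose data converge in $H^1\times L^2$. In the case of \eqref{model} it is the solution of \cite{LS}.

\begin{theorem}\label{thm1}
Let $n\geq2$, let $\alpha$ and $b$ be as above, and set
\[
\mathcal I\doteq\int_1^\infty t^{-\sigma}\,\alpha\big(t^{-\frac{n-1}2}\big)\dd t .
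\]
\begin{enumerate}
\item[\rm(i)] If $\mathcal I=\infty$, then $E[u](t)\to0$ as $t\to\infty$ for every finite energy solution $u$ of \eqref{general}.
\item[\rm(ii)] If $\mathcal I<\infty$, then for every finite energy solution $u$ there is a solution $u^+$ of the free wave equation, with finite energy, such that $E[u-u^+](t)\to0$ as $t\to\infty$. Moreover, if $u_0,u_1\in\mathcal C_0^\infty(\R^n)$ are not both zero and $\varepsilon>0$ is small enough, then the energy of the solution with data $(\varepsilon u_0,\varepsilon u_1)$ has a positive limit.
\end{enumerate}
In particular, the energy of every finite energy solution of \eqref{model} tends to zero if and only if $p\leq p_{\Gla}(n)$.
\end{theorem}

\begin{remark}
For $\alpha(s)=s^{p-1}$ the condition $\mathcal I=\infty$ means $\kappa\leq1$, where
\begin{align}\label{kappa}
\kappa\doteq\sigma+\tfrac{n-1}2(p-1).
\end{align}
The criterion also covers borderline cases. If $b=1$ and $\alpha(s)=s^{\frac2{n-1}}|\log s|^{-\gamma}$ near $s=0$, then the energy of all solutions tends to zero if and only if $\gamma\leq1$. No growth condition on $\alpha$ at infinity is needed.
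\end{remark}

\begin{theorem}\label{thm2}
Let $n\geq2$ and $\alpha(s)=s^{p-1}$ with $1+\frac{2(1-\sigma)}n<p\leq1+\frac{2(1-\sigma)}{n-1}$. With $\kappa$ as in \eqref{kappa}, set
\[
\tau(t)\doteq\int_0^t(1+s)^{-\kappa}\dd s,\qquad d_*\doteq\Big(n-\frac{2(1-\sigma)}{p-1}\Big)\min\Big\{1,\frac1{p-1}\Big\}.
\]
Let $u_0,u_1\in\mathcal C_0^\infty(\R^n)$ be of any size and not both zero, and let $0<d<d_*$. Then there is $C>0$ such that, for all $\varepsilon\in(0,1]$, the solution of \eqref{general} with data $(\varepsilon u_0,\varepsilon u_1)$ satisfies
\begin{align}\label{rate}
E[u](t)\leq C\varepsilon^2\big(1+\varepsilon^{p-1}\tau(t)\big)^{-d}\qquad\mbox{for all }t\geq0 .
\end{align}
Furthermore, the first time $T(\varepsilon)$ at which $E[u]=\frac12E[u](0)$ satisfies
\begin{align}\label{halflife}
C^{-1}\leq\varepsilon^{p-1}\,\tau(T(\varepsilon))\leq C .
\end{align}
\end{theorem}

\begin{remark}
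For \eqref{model} the rate \eqref{rate} is polynomial if $p<p_{\Gla}(n)$. If $p=p_{\Gla}(n)$ it is $(\log t)^{-d}$, with any $d<\frac12$ for $n=2$ and any $d<1$ for $n\geq3$. As $\varepsilon\to0$, \eqref{halflife} reads
\[
T(\varepsilon)\simeq\varepsilon^{-\left(\frac1{p-1}-\frac{n-1}2\right)^{-1}}\ \mbox{ if }p<p_{\Gla}(n),\qquad \log T(\varepsilon)\simeq\varepsilon^{-(p-1)}\ \mbox{ if }p=p_{\Gla}(n).
\]
These are the expressions which bound the lifespan for $u_{tt}-\Delta u=|u_t|^p$ in \cite{Zhou,PT}.
\end{remark}

We now describe the proofs and the origin of their ingredients. From \cite{Zhou,PT} we take the restriction to a characteristic strip, the lower bound for the nonlinear term on it, and the final comparison argument. In those papers a representation formula with a positive kernel allows one to discard the region outside the strip. The damping term has no sign, so we have to prove that this region carries little energy.

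We do this in three steps. First, monotonicity controls the energy of the derivatives of $u$ along translations, rotations and scaling. The combination of contraction and scaling goes back to B\'enilan and Crandall \cite{BC}, and scaling was exploited for \eqref{model} in \cite{TY}. Second, we use an identity of the type introduced by Klainerman and Sideris \cite{KS}. We do not treat the damping as an error term in it, but show that it is almost orthogonal to the principal term. This gives $u_t$ the decay of a free wave in certain $L^q$ spaces, for data of any size. Third, we apply a functional of Antonini and Merle \cite{AM} in a forward light cone to show that the energy approaches the cone, and a flux estimate to show that it stays there. The first case in Subsection \ref{decaysec} and the small data argument in Subsection \ref{scatsec} are versions of results of \cite{MM95}, included for completeness.

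\section{Proof of Theorem \ref{thm1}}

Let $\Lambda=\sqrt{-\Delta}$. The existence of $u^+$ in (ii) is equivalent to the convergence in $L^2$ of $e^{-it\Lambda}(u_t+i\Lambda u)$ as $t\to\infty$. This property and the property $E[u](t)\to0$ are both preserved under convergence in energy that is uniform in time. Hence it is enough to consider $u_0,u_1\in\mathcal C_0^\infty(B_R)$.

From now on we translate time so that \emph{the data are given at $t_0\doteq R+1$}. We denote the norm of $L^2(\R^n)$ by $\|\cdot\|$, and we put
\begin{gather*}
k=\tfrac{n-1}2,\qquad r=|x|,\qquad \rho=t-r,\qquad S=t\partial_t+x\cdot\nabla,\qquad\Omega_{ij}=x_i\partial_j-x_j\partial_i,\\
f(\xi)=\alpha(|\xi|)\,\xi,\qquad v=u_t,\qquad g=b\,f(v),\qquad E=E[u],\qquad D(t)=\int gv\dd x\geq0 .
\end{gather*}
Assumption \eqref{hypb} becomes
\begin{align}\label{hypb2}
b\simeq(t+r)^{-\sigma},\qquad|\partial b|\lesssim(t+r)^{-1}b\qquad\mbox{for }t\geq t_0 .
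\end{align}
Estimates involving second derivatives of $u$ are understood for almost every $t$. In Subsections \ref{secondsec}--\ref{concsec} the constants depend on $n$, $\sigma$, $B$, $R$ and the data, but they depend on $\alpha$ \emph{only through an upper bound for $\alpha(\|u_1\|_{L^\infty})$}.

\subsection{Strong solutions and second order estimates}\label{secondsec}

For $\xi,\zeta\in\R$ and $K\geq1$ we have
\begin{align}
(f(\xi)-f(\zeta))(\xi-\zeta)&\geq\tfrac12\alpha(|\zeta|)(\xi-\zeta)^2,\label{mono}\\
|f(\xi)\zeta|&\leq Kf(\xi)\xi+K^{-1}f(\zeta)\zeta .\label{young}
\end{align}
Indeed, twice the left-hand side of \eqref{mono} equals
\[
\big(\alpha(|\xi|)+\alpha(|\zeta|)\big)(\xi-\zeta)^2+\big(\alpha(|\xi|)-\alpha(|\zeta|)\big)(\xi^2-\zeta^2),
\]
and the last product is nonnegative. For \eqref{young}, distinguish the cases $|\zeta|\leq K|\xi|$ and $|\xi|<|\zeta|/K$.

We call a solution \emph{strong} if $u\in\mathcal C([t_0,\infty),H^1)\cap\mathcal C^1([t_0,\infty),L^2)$ and $g\in L^1_{\rm loc}([t_0,\infty),L^2)$. The energy identity for the linear wave equation applies to such solutions and gives
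\begin{align}\label{energy}
E'=-D,\qquad\int_{t_0}^\infty D\dd t\leq E(t_0).
\end{align}

\begin{lemma}\label{comparison}
Let $u$ and $\tilde u$ be strong solutions with the same $\alpha$ and with coefficients $b$ and $\tilde b$. If $|b-\tilde b|\leq hb$ for a constant $h\in[0,\frac12]$, then
\[
E[u-\tilde u](t)\leq E[u-\tilde u](t_0)+h^2E[\tilde u](t_0)\qquad\mbox{for all }t\geq t_0.
\]
\end{lemma}

\begin{proof}
Let $\tilde v=\tilde u_t$. By \eqref{mono} and $b\leq2\tilde b$,
\[
\big(bf(v)-\tilde bf(\tilde v)\big)(v-\tilde v)\geq b\,\alpha(|\tilde v|)\Big(\tfrac12(v-\tilde v)^2-h|\tilde v||v-\tilde v|\Big)\geq-h^2\,\tilde bf(\tilde v)\tilde v .
\]
Insert this in the energy identity for $u-\tilde u$ and use \eqref{energy} for $\tilde u$.
\end{proof}

\begin{lemma}\label{fields}
A strong solution with data in $\mathcal C_0^\infty(B_R)$ satisfies
\[
\|\partial\Gamma u(t)\|\leq C\qquad\mbox{for }t\geq t_0\mbox{ and }\Gamma\in\{1,\partial_t,\partial_j,\Omega_{ij},S\}.
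\]
\end{lemma}

\begin{proof}
The case $\Gamma=1$ follows from \eqref{energy}. Let $\psi=u_0+(t-t_0)u_1$. The function $w=u-\psi$ has zero data and solves
\[
w_{tt}-\Delta w+b\big(f(v)-f(u_1)\big)=\Delta\psi-bf(u_1).
\]
Since $w_t=v-u_1$, \eqref{mono} gives $E[w]'\leq C\|w_t\|$ on $[t_0,t_0+1]$. Hence
\begin{align}\label{lip}
\|\partial u(t_0+h)-\partial u(t_0)\|\leq Ch\qquad\mbox{for }0\leq h\leq1 .
\end{align}
For small $h>0$ let $\tilde u$ be one of the functions
\[
u(t+h,x),\qquad u(t,x+he_j),\qquad u(t,O_hx),\qquad e^{-h}u(e^ht,e^hx),
\]
where $O_h$ is the rotation by the angle $h$ in the $(x_i,x_j)$-plane. It is a strong solution with the same $\alpha$. Its coefficient $\tilde b$ is, respectively,
\[
b(t+h,x),\qquad b(t,x+he_j),\qquad b(t,O_hx),\qquad e^hb(e^ht,e^hx).
\]
In each case $|b-\tilde b|\leq Chb$ by \eqref{hypb2}. Also, $E[u-\tilde u](t_0)\leq Ch^2$ by \eqref{lip} and because the data lie in $\mathcal C_0^\infty$. Lemma \ref{comparison} yields $\|\partial(\tilde u-u)(t)\|\leq Ch$ for all $t\geq t_0$. As $h\to0$, the quotient $(\tilde u-u)/h$ converges in distributions to $\partial_tu$, $\partial_ju$, $\Omega_{ij}u$ and $Su-u$, respectively. The claim follows.
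\end{proof}

\begin{proposition}\label{existence}
For data in $\mathcal C_0^\infty(B_R)$ there is a unique strong solution. It is supported in $\{\rho\geq1\}$, and $\partial^2u$ and $g$ belong to $L^\infty([t_0,\infty),L^2)$. The energy of the difference of two strong solutions is nonincreasing.
\end{proposition}

\begin{proof}
The last assertion and uniqueness follow from \eqref{mono}. Choose nonnegative, nondecreasing Lipschitz functions $\alpha_N$, constant for large arguments, which converge to $\alpha$ locally uniformly. The corresponding $f_N$ are globally Lipschitz. So Picard iteration gives global strong solutions $u^N$, supported in $\{r\leq R+t-t_0\}=\{\rho\geq1\}$.

By Lemma \ref{fields}, $\partial u^N$ and $\partial^2u^N$ are bounded in $L^\infty_tL^2_x$, and by the equation so is $bf_N(u^N_t)$. Along a subsequence $u^N\to u$ in $\mathcal C([t_0,T],H^1)\cap\mathcal C^1([t_0,T],L^2)$ for every $T$, and $u^N_t\to u_t$ almost everywhere. Then $bf_N(u^N_t)\to bf(u_t)$ almost everywhere, and therefore weakly in $L^2_{\rm loc}$. The limit $u$ has the stated properties.
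\end{proof}

On the support of $u$ we have $1\leq\rho\leq t$ and $b\simeq t^{-\sigma}$. Hardy's inequality $\|w/\rho\|\leq2\|\nabla w\|$ for $w\in H^1_0(B_t)$, together with Lemma \ref{fields}, gives
\begin{align}\label{hardy}
\|\rho^{-1}u\|+\|\rho^{-1}Su\|+\|\rho^{-1}\Omega_{ij}u\|\leq C .
\end{align}

\subsection{Weighted estimates for the time derivative}

Consider the vector field
\[
P\doteq t\nabla v-\frac xt\,(x\cdot\nabla v).
\]
Its radial component is $t^{-1}(t^2-r^2)\partial_rv$. Its tangential component is $t\nabla_{\!\rm tan}v$, where $\nabla_{\!\rm tan}=\nabla-\frac xr\partial_r$. Thus $|P|^2\geq\rho^2|\partial_rv|^2+t^2|\nabla_{\!\rm tan}v|^2$.

\begin{lemma}\label{KSlemma}
We have $\|P\|+\|rg\|\leq C$ for $t\geq t_0$.
\end{lemma}

\begin{proof}
The commutators of $S$ and $\Omega_{ij}$ with the components of $\partial$ are constant linear combinations of those components. So $\|S\partial u\|+\|\Omega_{ij}\partial u\|\leq C$ by Lemma \ref{fields}. A direct computation gives
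\[
S\partial_iu-\sum_j\Omega_{ji}\partial_ju=t\partial_iv+x_i\Delta u,\qquad\frac{x_i}tSv=x_iv_t+\frac{x_i}t\,x\cdot\nabla v .
\]
Since $\Delta u-v_t=g$, the difference of these two expressions is $P_i+x_ig$. As $r\leq t$ on the support, we obtain
\begin{align}\label{sum}
\|P+xg\|\leq C .
\end{align}
We next bound the scalar product of $P$ and $xg$. Let $F(\xi)=\int_0^\xi f$, so that $0\leq F(\xi)\leq f(\xi)\xi$. Because $v\in H^1$ and $f(v)\in L^2$, truncation of $v$ shows that $F(v)\in W^{1,1}$ and $\nabla F(v)=f(v)\nabla v$. Integrating by parts and using \eqref{hypb2}, we find
\[
\Big|\int P\cdot xg\dd x\Big|=\Big|\int F(v)\dive\Big(\frac{t^2-r^2}t\,b\,x\Big)\dd x\Big|\leq CtD(t).
\]
Finally, \eqref{energy} and $t\partial_t=S-x\cdot\nabla$ give
\[
tD=-\int\partial u\cdot t\partial_t\partial u\dd x=-\int\partial u\cdot S\partial u\dd x-nE\leq C .
\]
The lemma follows by expanding the square in \eqref{sum}.
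\end{proof}

\begin{lemma}\label{sobolev}
If $m\geq0$ and $(n-2)m\leq2$, then $\big\|\rho^{\frac m2}|v|^{1+m}\big\|\leq C_m\,t^{-km}$ for $t\geq t_0$.
\end{lemma}

\begin{proof}
Let $q=2+2m$. In dimension $n$ the Sobolev embedding of $H^1$ into $L^q$ holds. We split $B_t$ into the ball $A_0=B_{t/2}$ and the shells $A_j=\{\ell_j<\rho\leq2\ell_j\}$, $j\geq1$, where $\ell_j=2^{-j-1}t$. On $A_j$ we have $\rho\simeq\ell_j$, also for $j=0$.

On $A_0$ we use the coordinates $x/t\in B_{1/2}$. On the shells we use $(\rho/\ell_j,x/r)\in(1,2]\times\mathbb S^{n-1}$. In these coordinates the gradient of $v$ is bounded by $C|P|$, and $\mathrm dx$ is comparable to $t^{n-1}\ell_j$ times the standard measure. The Sobolev inequality on the two fixed domains gives
\[
\|v\|_{L^q(A_j)}\leq C(t^{n-1}\ell_j)^{\frac1q-\frac12}\big(\|v\|_{L^2(A_j)}+\|P\|_{L^2(A_j)}\big).
\]
We raise this to the power $q$, multiply by $\ell_j^m$ and sum over $j$. Since $q\geq2$, the result is
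\[
\int\rho^m|v|^{q}\dd x\leq Ct^{-(n-1)m}(\|v\|+\|P\|)^q ,
\]
and Lemma \ref{KSlemma} concludes the proof.
\end{proof}

\subsection{Concentration on a characteristic strip}\label{concsec}

The quantity
\[
J(t)\doteq\int\Big(\frac\rho t\,|\partial u|^2+\Big|\nabla u+\frac xt\,v\Big|^2\Big)\dd x
\]
is small when the wave is outgoing and close to the light cone on the scale $t$. Since $\|\nabla u\|\leq\|v\|+J^{1/2}$, we have
\begin{align}\label{equi}
E\leq\tfrac32\|v\|^2+J .
\end{align}
The next lemma shows that if $J$ is small at one time, then most of the energy stays in a strip of fixed width at all later times.

\begin{lemma}\label{flux}
If $\ell>0$ and $t\geq T\geq\max\{t_0,4\ell\}$, then
\[
\int_{\{\rho\geq2\ell\}}|\partial u(t)|^2\dd x\leq\frac T\ell\,J(T)+C\,\frac\ell T .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. From $\partial_t|\partial u|^2-2\dive(v\nabla u)=-2gv\leq0$ we get, for $t\geq T$,
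\[
\frac{\mathrm d}{\mathrm dt}\int\chi\Big(\frac\rho\ell\Big)|\partial u|^2\dd x\leq\frac1\ell\int\chi'\Big(\frac\rho\ell\Big)\Big((v+\partial_ru)^2+|\nabla_{\!\rm tan}u|^2\Big)\dd x .
\]
In the last integral $\rho\leq2\ell$ and $r\geq t/2$. Moreover,
\[
t(v+\partial_ru)=Su+\rho\,\partial_ru,\qquad r^2|\nabla_{\!\rm tan}u|^2=\sum_{i<j}|\Omega_{ij}u|^2 .
\]
By \eqref{hardy}, the right-hand side of the differential inequality is at most $C\ell t^{-2}$. We integrate from $T$ to $t$, and use $\chi(\rho/\ell)\leq\rho/\ell$ at time $T$.
\end{proof}

To estimate $J$ we use the functional of \cite{AM} in similarity variables. For $\delta=0$ the computation below is the classical dilation identity of Morawetz.

\begin{lemma}\label{Jlemma}
For $t\geq t_0$ and $0<\delta<\frac12$ we have
\begin{align}
tJ(t)&\leq C\Big(C_0-\int_{t_0}^t\!\int g\,(Su+ku)\dd x\dd t'\Big),\label{J1}\\
t^{1-2\delta}J(t)&\leq C_\delta\Big(1+\int_{t_0}^tt'\!\int\rho\,g^2\dd x\dd t'\Big),\label{J2}
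\end{align}
where $C_0$ depends only on $n$, $R$ and the data.
\end{lemma}

\begin{proof}
Let $0\leq\delta<\frac12$ and $a=k-\delta>0$. Put
\[
s=\log t,\qquad y=x/t,\qquad u=t^{-a}\phi(s,y),\qquad Y=y\cdot\nabla_y,\qquad w=(1-|y|^2)^{-\delta}.
\]
The function $\phi$ is supported in $|y|\leq1-1/t$, where $w$ is smooth. We have
\begin{align*}
t^{a+2}u_{tt}&=(\partial_s-Y-a)(\partial_s-Y-a-1)\phi,\\
w^{-1}\dive_y\big(w(\nabla_y\phi-yY\phi)\big)&=\Delta_y\phi-Y^2\phi-(2a+1)Y\phi ,
\end{align*}
where we used $2a+1=n-2\delta$. Hence the equation becomes
\[
\phi_{ss}-w^{-1}\dive_y\big(w(\nabla_y\phi-yY\phi)\big)+a(a+1)\phi=(2a+1)\phi_s+2Y\phi_s-t^{a+2}g .
\]
Define
\[
H_\delta\doteq\frac12\int_{|y|<1}\Big(\phi_s^2+|\nabla_y\phi|^2-(Y\phi)^2+a(a+1)\phi^2\Big)w\dd y .
\]
We multiply the equation by $w\phi_s$ and integrate. Since $(2a+1)w-\dive_y(yw)=-2\delta w/(1-|y|^2)$, we obtain
\begin{align}\label{Hid}
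\frac{\mathrm dH_\delta}{\mathrm ds}=-2\delta\int\frac{w\,\phi_s^2}{1-|y|^2}\dd y-t^{a+2}\int w\,\phi_s\,g\dd y .
\end{align}

Next we compare $H_\delta$ with $J$. We have $t^{a+1}\partial u=(\phi_s-Y\phi-a\phi,\nabla_y\phi)$, and so
\[
t^{a+1}\Big(\nabla u+\frac xtv\Big)=\nabla_y\phi-yY\phi+y(\phi_s-a\phi).
\]
For $|y|<1$, both $(1-|y|)|\nabla_y\phi|^2$ and $|\nabla_y\phi-yY\phi|^2$ are at most $|\nabla_y\phi|^2-(Y\phi)^2$. As $w\geq1$ and $n-2a-2=2\delta-1$, it follows that
\begin{align}\label{JH}
J\leq C_\delta\,t^{2\delta-1}H_\delta .
\end{align}

If $\delta=0$, then $\phi_s=t^k(Su+ku)$, and \eqref{Hid} reads $\mathrm dH_0/\mathrm dt=-\int g(Su+ku)\dd x$. With \eqref{JH} this gives \eqref{J1}, where $C_0$ is the initial value of $H_0$.

If $\delta>0$, we absorb $\phi_s$ into the first term on the right of \eqref{Hid}. Using $1-|y|^2\leq2\rho/t$ and $\rho\geq1$, we get
\[
\frac{\mathrm dH_\delta}{\mathrm dt}\leq\frac{t^{2a+3}}{8\delta}\int(1-|y|^2)^{1-\delta}g^2\dd y\leq C_\delta\,t^{1-\delta}\int\rho^{1-\delta}g^2\dd x\leq C_\delta\,t\int\rho\,g^2\dd x .
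\]
With \eqref{JH} this gives \eqref{J2}.
\end{proof}

\subsection{Energy decay: the case $\mathcal I=\infty$}\label{decaysec}

Let $E_\infty=\lim_{t\to\infty}E(t)$. We first show that
\begin{align}\label{gu}
\int_{t_0}^T\!\int|gu|\dd x\dd t=o(T)\qquad\mbox{as }T\to\infty .
\end{align}
We have $|u(t)|\leq|u_0|+\int_{t_0}^t|v(t')|\dd t'$, and $b(t,x)\leq Cb(t',x)$ for $t'\leq t$. So \eqref{young} and \eqref{energy} give, for every $K\geq1$,
\[
\int|gu|\dd x\leq KtD(t)+\frac CK\Big(\int f(u_0)u_0\dd x+E(t_0)\Big).
\]
Since $D$ is integrable, $T^{-1}\int_{t_0}^TtD\dd t\to0$. Letting $T\to\infty$ and then $K\to\infty$ proves \eqref{gu}.

Put $\nu=\frac{2(1-\sigma)}n\in(0,1]$. We distinguish two cases. The range \eqref{gap} belongs to the second one.

\subsubsection*{Case $\limsup_{s\to0}s^{-\nu}\alpha(s)>0$}

Choose $c>0$ and $s_j\to0$ with $\alpha(s_j)\geq cs_j^\nu$. Fix $\eta\in(0,1)$ and define $T_j\to\infty$ by $s_j^2T_j^n=\eta$. For $t\leq T_j$ we split the support according to whether $|v|\leq s_j$ or not, and find
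\[
\|v(t)\|^2\leq Cs_j^2T_j^n+\frac{CT_j^\sigma}{\alpha(s_j)}D(t)\leq C\eta+C_\eta T_jD(t).
\]
We use this bound for $t\geq\sqrt{T_j}$, and $\|v\|^2\leq2E(t_0)$ for smaller $t$. Since $\int_{\sqrt{T_j}}^\infty D\dd t\to0$, for large $j$ we obtain
\[
\int_{t_0}^{T_j}\|v\|^2\dd t\leq C\eta T_j,\qquad\|u(T_j)\|\leq\|u_0\|+\int_{t_0}^{T_j}\|v\|\dd t\leq C\sqrt\eta\,T_j,
\]
with $C$ independent of $\eta$. Now integrate the identity
\[
2E=2\|v\|^2-\frac{\mathrm d}{\mathrm dt}\int uv\dd x-\int gu\dd x
\]
over $[t_0,T_j]$, divide by $T_j$ and let $j\to\infty$. By \eqref{gu} we get $E_\infty\leq C\sqrt\eta$. Hence $E_\infty=0$.

\subsubsection*{Case $\alpha(s)=o(s^\nu)$ as $s\to0$}

We claim that $J(t)\to0$. Given $\eta>0$, choose $s_0>0$ with $\alpha(s)\leq\eta s^\nu$ on $[0,s_0]$. Let $\Sigma_t=\{x:|v(t,x)|>s_0\}$. Lemma \ref{sobolev} with $m=\nu$ shows that $\meas\Sigma_t\to0$ and that
\[
\|\rho g\|_{L^2(\R^n\setminus\Sigma_t)}\leq C\eta\,t^{-\sigma+1-\frac\nu2}\big\|\rho^{\frac\nu2}|v|^{1+\nu}\big\|\leq C\eta\,t^{1-\sigma-\frac{n\nu}2}=C\eta .
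\]
Outside $\Sigma_t$ we combine this with \eqref{hardy}. On $\Sigma_t$ we use $Su=tv+x\cdot\nabla u$ and $gv\geq0$. This gives
\[
-\int g(Su+ku)\dd x\leq C\eta+\|rg\|\,\|\nabla u\|_{L^2(\Sigma_t)}+k\int|gu|\dd x .
\]
The middle term tends to zero. Indeed, $\|rg\|\leq C$ by Lemma \ref{KSlemma}, while $\meas\Sigma_t\to0$ and $\nabla u$ is bounded in $H^1$, hence in $L^q$ for some $q>2$. So \eqref{J1} and \eqref{gu} give $\limsup_{t\to\infty}J(t)\leq C\eta$, and the claim follows.

Suppose now that $E_\infty>0$. We apply Lemma \ref{flux} with $\ell=\eta T$, choosing first $\eta\in(0,\frac14]$ small and then $T$ large. In this way we fix $\ell$ and $T$ such that
\[
\int_{\{\rho\geq2\ell\}}|\partial u(t)|^2\dd x\leq\tfrac16E_\infty\quad\mbox{and}\quad J(t)\leq\tfrac14E_\infty\qquad\mbox{for all }t\geq T .
\]
By \eqref{equi} we have $\|v\|^2\geq\frac12E_\infty$, and therefore
\[
\int_{\{0\leq\rho\leq2\ell\}}v^2\dd x\geq\tfrac13E_\infty\qquad\mbox{for all }t\geq T .
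\]
The strip $\{0\leq\rho\leq2\ell\}$ has measure at most $C\ell t^{2k}$. So, for a small constant $c>0$, its points with $|v|\leq ct^{-k}$ contribute at most $\frac16E_\infty$ to the last integral. The remaining points give
\[
D(t)\gtrsim t^{-\sigma}\alpha(ct^{-k})\,E_\infty\qquad\mbox{for }t\geq T .
\]
After a dilation of $t$, the assumption $\mathcal I=\infty$ shows that the right-hand side is not integrable. This contradicts \eqref{energy}, and (i) is proved.

\subsection{Scattering: the case $\mathcal I<\infty$}\label{scatsec}

Take $m=3$ if $n=2$ and $m=\frac2{n-2}$ if $n\geq3$. Then $km>1$. For $j\geq0$ let $V_j=\{x:2^{-j-1}<|v(t,x)|\leq2^{-j}\}$. The energy bound and Lemma \ref{sobolev} give
\[
\|g\|_{L^2(V_j)}\leq Ct^{-\sigma}\alpha(2^{-j})\,\|v\|_{L^2(V_j)}\leq Ct^{-\sigma}\alpha(2^{-j})\min\big\{1,(2^jt^{-k})^m\big\}.
\]
We split the time integral at $t=2^{j/k}$ and obtain
\[
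\int_{t_0}^\infty\|g\|_{L^2(\{|v|\leq1\})}\dd t\leq C\sum_{j\geq0}\alpha(2^{-j})\,2^{j(1-\sigma)/k}\leq C\big(\alpha(1)+\mathcal I\big).
\]
The last step uses $\alpha(t^{-k})\geq\alpha(2^{-j})$ for $2^{(j-1)/k}\leq t\leq2^{j/k}$. On the other hand, $\|g\|_{L^1(\{|v|>1\})}\leq D(t)$. Since $L^1$ and $L^2$ both embed into $H^{-n}$, we conclude that $g\in L^1([t_0,\infty),H^{-n})$.

The function $z=e^{-it\Lambda}(v+i\Lambda u)$ satisfies $z_t=-e^{-it\Lambda}g$, so it converges in $H^{-n}$ as $t\to\infty$. It is bounded in $H^1$ by Lemma \ref{fields}. By interpolation it converges in $L^2$, which is the first assertion in (ii).

Finally, let $u$ have data $(\varepsilon u_0,\varepsilon u_1)$, and let $\varphi$ be the free wave with the same data. By \eqref{young} with $K=1$,
\[
E[u-\varphi]'=-\int bf(v)(v-\varphi_t)\dd x\leq\int bf(\varphi_t)\varphi_t\dd x .
\]
The classical bounds $\|\varphi_t\|\leq C\varepsilon$ and $\|\varphi_t\|_{L^\infty}\leq C\varepsilon t^{-k}$ then yield
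\begin{align}\label{free}
E[u-\varphi](t)\leq C\varepsilon^2\int_{t_0}^ts^{-\sigma}\alpha(C\varepsilon s^{-k})\dd s .
\end{align}
This estimate holds whether or not $\mathcal I$ is finite. If $\mathcal I<\infty$, then $\alpha(0)=0$, and by dominated convergence the right-hand side is $o(\varepsilon^2)$ as $\varepsilon\to0$, uniformly in $t$. Since $E[\varphi]$ is a fixed positive multiple of $\varepsilon^2$, we get $E_\infty>0$ for small $\varepsilon$. This ends the proof of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

We keep the translation of time and replace $u$ by $u/\varepsilon$. The new function has data $(u_0,u_1)$ and solves \eqref{general} with
\[
\alpha(s)=\lambda s^{p-1},\qquad\lambda\doteq\varepsilon^{p-1}\leq1 .
\]
Hence the constants in Subsections \ref{secondsec}--\ref{concsec} are independent of $\varepsilon$. We put
\[
\beta=(p-1)d,\qquad\beta_*=(p-1)d_*,\qquad\Theta(t)=1+\lambda\int_{t_0}^ts^{-\kappa}\dd s .
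\]
Estimate \eqref{rate} is equivalent to $E\leq C\Theta^{-d}$. The assumption on $p$ means that
\begin{align}\label{range}
0\leq1-\kappa<\tfrac{p-1}2 .
\end{align}
Moreover, $\beta_*=2\kappa+p-3$ if $p\leq2$, and $\beta_*=1-\frac{2(1-\kappa)}{p-1}$ if $p>2$. In both cases $0<\beta<\beta_*\leq1$.

\subsection{The energy outside the strip}

Since $p-1\leq\frac2{n-1}$, Lemma \ref{sobolev} applies with $m=p-1$ and gives
\begin{align}\label{gweight}
\int\rho^{p-1}g^2\dd x\leq Ct^{-2\kappa}.
\end{align}
We deduce that
\begin{align}\label{grho}
\int\rho\,g^2\dd x\leq Ct^{-1-\beta_*}.
\end{align}
If $p\leq2$, this follows from \eqref{gweight} and $\rho\leq t^{2-p}\rho^{p-1}$. Let $p>2$. Then $\|g\|\leq Ct^{-1}$: on $\{r\geq t/2\}$ this is Lemma \ref{KSlemma}, and on $\{r\leq t/2\}$ it follows from \eqref{gweight} and \eqref{range}. H\"older's inequality now gives
\[
\int\rho\,g^2\dd x\leq\Big(\int g^2\dd x\Big)^{1-\frac1{p-1}}\Big(\int\rho^{p-1}g^2\dd x\Big)^{\frac1{p-1}}\leq Ct^{-2+\frac{2(1-\kappa)}{p-1}},
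\]
which is \eqref{grho}.

We insert \eqref{grho} in \eqref{J2}, with $0<2\delta<\beta_*-\beta$, and find
\begin{align}\label{Jrate}
J(t)\leq Ct^{2\delta-\beta_*}\log(1+t)\leq Ct^{-\beta}.
\end{align}
This implies
\begin{align}\label{tail}
\int_{\{\rho\geq2\ell\}}|\partial u(t)|^2\dd x\leq C\ell^{-\frac\beta{2-\beta}}\qquad\mbox{for all }t\geq t_0\mbox{ and }\ell\geq t_0 .
\end{align}
Indeed, let $T=4\ell^{2/(2-\beta)}\geq4\ell$. For $t\leq T$ the integral is at most $tJ(t)/\ell\leq CT^{1-\beta}/\ell$. For $t\geq T$, Lemma \ref{flux} bounds it by $CT^{1-\beta}/\ell+C\ell/T$. Both $T^{1-\beta}/\ell$ and $\ell/T$ are constant multiples of $\ell^{-\beta/(2-\beta)}$.

\subsection{Comparison argument}

The strip $\{0\leq\rho\leq2\ell\}$ has measure at most $C\ell t^{n-1}$, and $\int|v|^{p+1}\dd x\leq C\lambda^{-1}t^\sigma D$. By H\"older's inequality,
\[
\int_{\{0\leq\rho\leq2\ell\}}v^2\dd x\leq C\Big(\ell^{\frac{p-1}2}\,\lambda^{-1}t^\kappa D\Big)^{\frac2{p+1}} .
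\]
We take $\Theta$ as the independent variable, so that $\lambda^{-1}t^\kappa D=-\mathrm dE/\mathrm d\Theta$. At each time we choose the width
\[
\ell=t_0\,\Theta^{\frac{2-\beta}{p-1}} .
\]
Then the right-hand side of \eqref{tail} is at most $C\Theta^{-d}$. By \eqref{range} we have $\Theta\leq Ct^{p-1}$, so \eqref{Jrate} gives $J\leq C\Theta^{-d}$ as well. Therefore \eqref{equi} yields
\begin{align}\label{ode}
E\leq C_1\Big(-\Theta^{1-\frac\beta2}\,\frac{\mathrm dE}{\mathrm d\Theta}\Big)^{\frac2{p+1}}+C_1\Theta^{-d}
\end{align}
almost everywhere. This is the counterpart of \eqref{blowupODE}.

The function $G\doteq\Theta^dE$ is locally absolutely continuous. Where $G\geq2C_1$, \eqref{ode} gives $-\mathrm dE/\mathrm d\Theta\geq c\,\Theta^{\frac\beta2-1}E^{\frac{p+1}2}$. Since $\beta=(p-1)d$, this can be written as
\[
\Theta\,\frac{\mathrm dG}{\mathrm d\Theta}\leq G\Big(d-c\,G^{\frac{p-1}2}\Big).
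\]
So $G$ is nonincreasing on every interval on which it exceeds $M\doteq\max\{2C_1,(d/c)^{2/(p-1)}\}$. It follows that $G\leq\max\{M,E(t_0)\}$, which proves \eqref{rate}.

At the time when $E=\frac12E(t_0)$, the bound $E\leq C\Theta^{-d}$ gives $\Theta\leq C$. This is the upper bound in \eqref{halflife}. In the present normalization \eqref{free} reads $E[u-\varphi]\leq C(\Theta-1)$, where $E[\varphi]=E(t_0)$. At the same time, the triangle inequality gives
\[
\big(1-2^{-\frac12}\big)^2E(t_0)\leq E[u-\varphi]\leq C(\Theta-1).
\]
This is the lower bound in \eqref{halflife}, and Theorem \ref{thm2} is proved.

\section{Final remarks and open problems}

For \eqref{model}, Theorem \ref{thm1} extends the decay range $p\leq1+\frac2n$ of \cite{MM95} to the optimal range $p\leq p_{\Gla}(n)$. Above it, the theorem gives scattering for all exponents, all dimensions $n\geq2$ and all finite energy data. For $(n,p)=(2,3)$, estimate \eqref{rate} gives
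\[
\|\partial u(t)\|\leq C_\delta\,\varepsilon\big(1+\varepsilon^2\log(1+t)\big)^{-\frac14+\delta}\qquad\mbox{for every }\delta>0 .
\]
This is the rate found in \cite{KMuS,KMaS} for small data, now without a restriction on the size. Those papers also treat systems and nonlinearities that are not monotone, to which our method does not apply.

The time scale $\varepsilon^{p-1}\tau(t)$ in Theorem \ref{thm2} is sharp by \eqref{halflife}, but we do not claim that the exponent $d_*$ is. Let $E_\varepsilon$ be the energy of the solution with data $(\varepsilon u_0,\varepsilon u_1)$. For large $t$ we have
\[
c\,\tau(t)^{-\frac2{p-1}}\leq\sup_{0<\varepsilon\leq1}E_\varepsilon(t)\leq C\,\tau(t)^{-d}.
\]
The upper bound follows from \eqref{rate}, and the lower bound from \eqref{halflife} with $\varepsilon^{p-1}$ a small multiple of $1/\tau(t)$. So the uniform decay is polynomial for $\kappa<1$ and logarithmic for $\kappa=1$. The best exponent remains to be found. Our $d_*$ tends to zero at the lower end of the range of $p$, which is probably a defect of the proof.

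The bound on $\partial b$ in \eqref{hypb} is used in Lemmas \ref{fields} and \ref{KSlemma}. We do not know whether Theorem \ref{thm1} holds for coefficients that satisfy only the two-sided bound on $b$. We also leave open whether, for $\mathcal I<\infty$, a nonzero solution can have the scattering state $u^+=0$.

\end{document}
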